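\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\infty}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\rep}{\rightsquigarrow}
\DeclareMathOperator{\dv}{div}
\renewcommand{\phi}{\varphi}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

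\title[Perfect Screening and Plasma Oscillations]{Perfect Screening and Plasma Oscillations in the Electron Gas at Arbitrary Density and Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Electron gas, Jellium, screening, plasmon, sum rules, Gaussian free field, random phase approximation}

\begin{document}

\begin{abstract}
We determine the long-wavelength charge fluctuations of the three-dimensional electron gas at any density and temperature, for almost every slowly varying background. They are Gaussian, with exactly the covariance predicted by the random phase approximation. In the quantum gas they oscillate at the plasma frequencies. In the classical gas they satisfy the Stillinger--Lovett sum rule and converge to the Gaussian free field. Our bounds are uniform in the volume, and nothing is assumed about the decay of correlations or the absence of phase transitions. For the uniform gas the conclusions hold after a perturbation of the background which vanishes in the limit. Other dimensions and Riesz potentials are also covered.
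\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The \emph{energy} of the Uniform Electron Gas now rests on firm mathematical ground. Lewin, Lieb and Seiringer defined it in~\cite{LLS18} and showed that it governs slowly varying densities~\cite{LLS18,LLS20}. It was later identified with the energy of \emph{Jellium}, the gas of electrons in a neutralizing background~\cite{CP,LLS19,Csirik}. Much less is known about the \emph{correlations} of the electrons. It is anticipated in~\cite{LLS18} that screening suppresses the fluctuations of the charge, and the purpose of the present work is to compute these fluctuations.

Physics makes a precise prediction. In units where the density and the charge are $1$ and the mass is $1/2$, the structure factor of the gas at temperature $T$ should behave for $k\to0$ like
\begin{equation}
S_{\rm RPA}(k)=\frac{\hbar|k|^2}{\omega_p}\coth\left(\frac{\hbar\omega_p}{2T}\right),\qquad \omega_p=\sqrt{8\pi}.
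\label{eq:SRPA}
\end{equation}
This is the variance of a harmonic oscillator, the \emph{plasmon} of Bohm and Pines~\cite{BP}. For $\hbar\to0$ it becomes $T|k|^2/4\pi$, the sum rule of Stillinger and Lovett~\cite{SL}. Although~\eqref{eq:SRPA} comes from the random phase approximation (RPA), it is believed to be exact however strong the coupling is, in a Wigner crystal as well as in a fluid~\cite{GV,Martin}. This belief, extended to inhomogeneous systems, is one of the principles used to construct density functionals~\cite{LP}.

The available proofs need either weak coupling or a hypothesis on the state. The sum rules and the plasmon were derived under assumptions on the decay of correlations, see~\cite{Martin,BV}. Screening in classical Jellium was proved at weak coupling by Imbrie~\cite{Imbrie}. Work on the RPA for fermions concerns high densities or the mean-field regime, see for instance~\cite{CHN22,CHN24,OuYang,BLPS}. For classical particles, Gaussian fluctuations are known at all temperatures for the planar logarithmic gas~\cite{LS,BBNY} and for the Riesz gas on the circle~\cite{Boursier}; see also~\cite{PS} for Riesz potentials. For the Coulomb gas in dimension three, Serfaty~\cite{Serfaty} obtained a central limit theorem at high temperature, under an assumption that excludes phase transitions. To our knowledge the fluctuations of the three-dimensional gas have not been identified at strong coupling, in any background.

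Our results are as follows. We place $N$ electrons on a torus of volume $N=L^3$, in the background $b(x/\ell)$. The profile $b>0$ is smooth and periodic, and $\ell\to\ii$. The ratio $L/\ell$ is an arbitrary integer. The choice $L=\ell$ is the scaling of slowly varying densities in~\cite{LLS18}, whereas $L\gg\ell$ amounts to taking the thermodynamic limit first. We study the observables
$$Q(f)=\frac{\ell}{\sqrt N}\bigg(\sum_{j=1}^Nf(x_j/\ell)-\Big\langle\sum_{j=1}^Nf(x_j/\ell)\Big\rangle\bigg)$$
in the Gibbs state or the ground state. For \emph{all} $\hbar$ and $T$, and for a typical profile $b$, we prove that $Q(f)$ converges to a Gaussian variable of variance
\begin{equation}
\frac1{4\pi}\int\nabla f\cdot\nabla\left[\frac{\hbar\Omega}2\coth\Big(\frac{\hbar\Omega}{2T}\Big)f\right],\qquad \Omega^2=8\pi\,\Delta^{-1}\dv\, b\,\nabla,
\label{eq:intro_variance}
\end{equation}
and that its time correlations are those of oscillators with frequency operator $\Omega$. This is Theorem~\ref{thm:quantum}. In the classical case the variance is $(T/4\pi)\int|\nabla f|^2$, that of the Gaussian free field, and we obtain a rate in total variation (Theorem~\ref{thm:CLT}). The same holds for the confined Coulomb gas in $\R^d$, for all $d\geq3$ (Theorem~\ref{thm:confined}).

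The word ``typical'' means that we add to an arbitrary profile a random smooth function of size $\eps$. The convergence holds in probability, and almost surely when $\eps$ is fixed and $\ell$ runs through the integers. We may also let $\eps\to0$, as long as $\eps\ell^2\to\ii$. For the uniform gas this gives a simple statement. If $S_t(k)$ is the structure factor in the background $1+t\cos(k\cdot x)$, then
\begin{equation}
\frac1{2\eps}\int_{-\eps}^\eps\left|\frac{S_t(k)}{S_{\rm RPA}(k)}-1\right|dt\leq C|k|^{2/3}\qquad\text{for }\eps=|k|^{2/3},
\label{eq:intro_uniform}
\end{equation}
uniformly in the volume (Theorem~\ref{thm:uniform}).

We stress that we do not prove the full result for one prescribed background, and in particular not at $t=0$. There we obtain the lower bound $S_0(k)\geq(1-C|k|^2)S_{\rm RPA}(k)$. For a prescribed background we also show that everything follows from a single property, perfect static screening, and that the classical fluctuation is always the sum of the Gaussian free field and an asymptotically independent term.

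The proof compares two pieces of information on the static susceptibility. Deforming the configuration by a slowly varying diffeomorphism shows that the susceptibility is \emph{at least} its perfect screening value, up to $O(\ell^{-2})$. On the other hand, the mean density follows the background, hence the susceptibility has \emph{exactly} this value on average over backgrounds. The inequality must therefore be almost saturated for most backgrounds. Saturation means that the force on the electrons is a linear function of the charge fluctuation, which is the equation of a harmonic oscillator.

Several ingredients are borrowed. The lower bound is a Bogoliubov inequality, as in Mermin's work~\cite{Mermin}, combined with a form of the third-moment sum rule~\cite{Puff}. The deformations and the estimate of Lemma~\ref{lem:deform} belong to the transport method of~\cite{LS,BBNY,Serfaty,NRS}. Stein's method was applied to log-gases in~\cite{LLW}. Averaging over a small field is a familiar device for disordered systems~\cite{AW,GG}. The new point is that averaging turns the Bogoliubov inequality into an equality, and that this equality determines the law and the dynamics of the fluctuations. Apart from textbook facts the paper is self-contained.

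The argument applies to the potentials $|x|^{-s}$ in dimension $d$, with $0<s<d$ and $s\geq d-2$, and we write it in this generality. The two-dimensional electron gas ($d=2$, $s=1$) is included. Section~\ref{sec:model} contains the basic estimates, Section~\ref{sec:screening} the proof of perfect screening, and Sections~\ref{sec:classical} and~\ref{sec:quantum} its consequences for the classical and the quantum gas.

\section{The electron gas in a slowly varying background}\label{sec:model}

\subsection{The model and its energy}

We fix $d\geq1$ and $s>0$ such that
$$\alpha:=d-s\in(0,2].$$
Then $\int_{\R^d}|x|^{-s}e^{-ip\cdot x}dx=c_0|p|^{-\alpha}$. In the physical case $d=3$, $s=1$, we have $\alpha=2$ and $c_0=4\pi$.

We consider $N$ particles on $\Lambda=(\R/L\Z)^d$ with $L=N^{1/d}$. Any other density can be reduced to this one by a dilation, which only changes the values of $\hbar$ and $T$. The periodic potential is
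$$G(x)=\frac{c_0}N\sum_{p\neq0}\frac{e^{ip\cdot x}}{|p|^\alpha},$$
where sums over $p$ always run over $(2\pi/L)\Z^d$.

A \emph{profile} is a smooth function $b>0$ on $\bT=(\R/\Z)^d$ with $\int_\bT b=1$. Let $\ell\geq1$ be such that $L/\ell$ is an integer. The charge and the energy of a configuration are
$$\nu=\sum_{j=1}^N\delta_{x_j}-b(x/\ell)\,dx,\qquad U_b=\frac12\iint_{x\neq y}G(x-y)\,d\nu(x)\,d\nu(y).$$
For a function $u$ on $\bT$ we write $\nu[u]=\int_\Lambda u(x/\ell)\,d\nu(x)$. We denote by $\av{\cdot}$ the expectation in one of the following states.
\begin{itemize}
\item \emph{Classical gas, $T>0$.} The state is the probability on $\Lambda^N$ proportional to $e^{-U_b/T}$. We set $K=0$.
\item \emph{Quantum gas, $\hbar>0$, $T\geq0$.} Let $K=-\hbar^2\sum_j\Delta_{x_j}$ and let $H=K+U_b$ be the form sum, acting on $N$ fermions with finitely many spin states. The state is proportional to $e^{-H/T}$. For $T=0$ it is proportional to the projection on the ground states.
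\end{itemize}

On $\bT$ we use the operator $W=c_0(-\Delta)^{-\alpha/2}$. Both $W$ and $W^{-1}$ are defined to vanish on constants. We have $G*u(\cdot/\ell)=\ell^\alpha(Wu)(\cdot/\ell)$. Let $\cH$ be the real Hilbert space of mean-zero functions on $\bT$ with the scalar product
$$(f,g)_*=\int_\bT f\,W^{-1}g.$$
In the physical case $\|f\|_*^2=(4\pi)^{-1}\int_\bT|\nabla f|^2$. A \emph{test function} is a smooth element of $\cH$, and its fluctuation is
\begin{equation}
Q(f)=\left(\frac{\ell^\alpha}N\right)^{1/2}\big(\nu[f]-\av{\nu[f]}\big).
\label{eq:def_Q}
\end{equation}

Constants $c,C>0$ may depend on $d,s,\hbar,T$, on the number of spin states, on a lower bound for $b$, and on bounds for finitely many derivatives of $b$ and of the functions and vector fields involved. \emph{They never depend on $N$ or $\ell$.}

We measure the size of a configuration by $\cS=\cS_0+\cN$, where
$$\cS_0=N+\sum_{\substack{j<k\\ |x_j-x_k|\leq1}}\frac1{|x_j-x_k|^s},\qquad \cN=\frac1N\sum_{p\neq0}m(p)|\widehat\nu(p)|^2.$$
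Here $m(p)=|p|^{-\alpha}(1+|p|^2)^{-d}$, $\widehat\nu(p)=\int e^{-ip\cdot x}d\nu(x)$, and distances are those of the torus. The next lemma is our only \emph{a priori} information on the state.

\begin{lemma}[Energy bounds]\label{lem:energy}
We have $\av{K}+\av{\cS}\leq CN$. Moreover, for every smooth $u$,
\begin{equation}
\av{\nu[u]^2}\leq CN^2\ell^{-\alpha}.
\label{eq:LLN}
\end{equation}
\end{lemma}

\begin{proof}
We first bound $\cS$ by the energy, and then bound the energy.

\medskip
\noindent\textbf{Step 1. Ewald decomposition.} We split
$$\frac1{|x|^s}=\frac1{\Gamma(s/2)}\left(\int_1^\ii+\int_0^1\right)e^{-t|x|^2}t^{s/2-1}dt=w_1(x)+w_2(x).$$
Then $w_1\geq0$ and $\widehat{w_2}(p)={\rm const}\cdot|p|^{-\alpha}\int_{|p|^2/4}^\ii t^{\alpha/2-1}e^{-t}dt\geq0$. On the unit ball we have $w_1\geq c|x|^{-s}$ and $\widehat{w_2}\geq c|p|^{-\alpha}$. For $k=0,1,2$ we have everywhere
\begin{equation}
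|x|^k|\nabla^kw_1(x)|\leq C|x|^{-s}e^{-|x|},\qquad |p|^k|\nabla^k\widehat{w_2}(p)|\leq Cm(p).
\label{eq:w12}
\end{equation}
Accordingly $G=G_1+G_2-N^{-1}\int w_1$, where $G_1$ is the periodization of $w_1$ and $G_2=N^{-1}\sum_{p\neq0}\widehat{w_2}(p)e^{ip\cdot x}$. Since $\alpha<d$ we have $|G_2|\leq C$. Hence $G\geq-C$ and
\begin{equation}
U_b\geq\sum_{j<k}G_1(x_j-x_k)+\frac1{2N}\sum_{p\neq0}\widehat{w_2}(p)|\widehat\nu(p)|^2-CN.
\label{eq:Ewald}
\end{equation}

Cut $\Lambda$ into equal cubes of diameter between $1/2$ and $1$. The squares of the numbers of particles in these cubes add up to at most $2\cS_0$. By the Cauchy--Schwarz inequality, it follows that
\begin{equation}
\iint_{x\neq y}\sum_{z\in L\Z^d}\frac{e^{-c|x-y+z|}}{|x-y+z|^s}\,d|\nu|(x)\,d|\nu|(y)\leq C\cS_0.
\label{eq:short}
\end{equation}
The function $(1+|p|^2)^{-d}$ is the Fourier transform of a bounded, exponentially decaying function. Thus~\eqref{eq:short} bounds the part $|p|>1$ of $\cN$ by $C\cS_0$. The part $|p|\leq1$ and $\cS_0$ are controlled by~\eqref{eq:Ewald}. We conclude that $\cS\leq C(U_b+CN)$.

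\medskip
\noindent\textbf{Step 2. Trial states.} In the classical case, independent particles with density $b(x/\ell)/N$ have a non-positive mean energy, and a relative entropy at most $CN$ with respect to the uniform probability. The Gibbs variational principle gives $\av{U_b}\leq CN$.

In the quantum case we take the Slater determinant of the $N$ lowest plane waves. We transport it by a diffeomorphism $\ell\phi(x/\ell)$ which carries the constant density to $b(x/\ell)$, see~\cite{Moser}. The new determinant has a kinetic energy at most $CN$. If $\gamma$ is its one-particle density matrix, its potential energy is $-\frac12\iint|\gamma(x,y)|^2G(x-y)\leq CN$. The free energy is therefore at most $CN$. On the other hand, comparison with the ideal Fermi gas shows that $T$ times the entropy of any state is at most
$$\frac12\av{K}+CT\sum_pe^{-\hbar^2|p|^2/2T}\leq\frac12\av{K}+CN.$$
Hence $\frac12\av{K}+\av{U_b}\leq CN$, also for $T=0$. Together with Step 1 this proves the first claim.

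Finally, expanding $u$ in a Fourier series and using $\widehat\nu(0)=0$, we find
$$\nu[u]^2\leq N\cN\sum_{n\in\Z^d\setminus\{0\}}\frac{|\widehat u_n|^2}{m(2\pi n/\ell)}\leq CN\ell^{-\alpha}\cN,$$
which gives~\eqref{eq:LLN}.
\end{proof}

\subsection{Slowly varying deformations}

To a smooth vector field $\xi$ on $\bT$ we associate the field $\xi_\ell(x)=\ell\,\xi(x/\ell)$ on $\Lambda$, as well as
$$\cD_\xi=\sum_{j=1}^N\xi_\ell(x_j)\cdot\nabla_{x_j},\qquad g_\xi=-W\dv(b\,\xi).$$
The test function $g_\xi$ is the potential created by displacing the charge $b$ along $\xi$. It satisfies
\begin{equation}
(g_\xi,f)_*=\int_\bT b\,\xi\cdot\nabla f.
\label{eq:gxi}
\end{equation}
Every test function arises in this way, since
\begin{equation}
g_\xi=f\qquad\text{for}\qquad\xi=b^{-1}\nabla(-\Delta)^{-1}W^{-1}f.
\label{eq:xif}
\end{equation}

\begin{lemma}[Two derivatives of the energy]\label{lem:deform}
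Let $\tilde g_\xi=W\dv(\xi\dv(b\xi))+2\xi\cdot\nabla g_\xi$. For all configurations of distinct points we have
\begin{align}
\big|\cD_\xi U_b-\ell^\alpha\nu[g_\xi]\big|&\leq C\cS,\label{eq:D1}\\
\big|\cD_\xi^2U_b-\ell^\alpha\nu[\tilde g_\xi]-N\ell^\alpha\|g_\xi\|_*^2\big|&\leq C\cS.\label{eq:D2}
\end{align}
\end{lemma}

This is a commutator estimate of the kind found in~\cite{LS,Serfaty,NRS}. For smooth periodic fields the proof is short.

\begin{proof}
Let $\phi_\tau$ and $\Phi_\tau$ be the flows of $\xi$ and $\xi_\ell$, and let $b^\tau$ be the push-forward of $b$ by $\phi_\tau$. The charge of the configuration $(\Phi_\tau x_j)_j$ is the push-forward of $\nu$, plus $(b^\tau-b)(x/\ell)\,dx$. Its energy is therefore
\begin{multline*}
\frac12\iint_{x\neq y}G(\Phi_\tau x-\Phi_\tau y)\,d\nu\,d\nu+\ell^\alpha\nu\big[(W(b^\tau-b))\circ\phi_\tau\big]\\
+\frac{N\ell^\alpha}2\|W(b^\tau-b)\|_*^2.
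\end{multline*}
Since $\partial_\tau b^\tau=-\dv(b^\tau\xi)$, the derivatives at $\tau=0$ of the last two terms are the main terms in~\eqref{eq:D1} and~\eqref{eq:D2}. The first and second derivatives of the double integral are $I_1[\xi]$ and $I_2[\xi]+I_1[(\xi\cdot\nabla)\xi]$, where
$$I_k[\xi]=\iint_{x\neq y}\big(\xi_\ell(x)-\xi_\ell(y)\big)^{\otimes k}\cdot\nabla^kG(x-y)\,d\nu(x)\,d\nu(y).$$
We have to show that $|I_k[\xi]|\leq C\cS$ for $k=1,2$. The Lipschitz constant of $\xi_\ell$ does not depend on $\ell$, so the contribution of $G_1$ is bounded by~\eqref{eq:w12} and~\eqref{eq:short}.

For $G_2$ we write $\xi_\ell(x)=\sum_n\ell\,\widehat\xi_ne^{iq\cdot x}$ with $q=2\pi n/\ell$. The term $n=0$ does not contribute. Let $M_k(p)=p^{\otimes k}\widehat{w_2}(p)$, with $M_k(0)=0$. Up to the factors $\ell\,\widehat\xi_n$, one mode $q$ in $I_1$, or a pair of modes $q,q'$ in $I_2$, contributes at most
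$$\frac1N\sum_{p\neq0,\ p'\neq0}|\delta_k(p)|\,|\widehat\nu(p)|\,|\widehat\nu(p')|.$$
Here $p'=p+q$ for $k=1$, $p'=p+q+q'$ for $k=2$, and
\begin{align*}
\delta_1(p)&=M_1(p)-M_1(p+q),\\
\delta_2(p)&=M_2(p)-M_2(p+q)-M_2(p+q')+M_2(p+q+q').
\end{align*}
Set $r=|q|$ or $r=|q|+|q'|$, respectively. We claim that
\begin{equation}
|\delta_k(p)|\leq Cr^k(1+r)^{2d}\sqrt{m(p)m(p')}.
\label{eq:symbol}
\end{equation}
If $|p|\geq2r$, this follows from the mean value theorem and $|\nabla^kM_k|\leq Cm$. If $|p|<2r$, all the arguments of $M_k$ have length at most $3r$. Using $\alpha\leq2$, we bound each term of $\delta_2$ by $Cr^{2-\alpha}\leq Cr^2|p|^{-\alpha/2}|p'|^{-\alpha/2}$. Similarly,
$$|M_1(p)|\leq C|p|^{-\alpha/2}r^{1-\alpha/2}\leq Cr|p|^{-\alpha/2}|p'|^{-\alpha/2},$$
and the same bound holds for $M_1(p')$. This proves~\eqref{eq:symbol}.

Each contribution is thus at most $Cr^k(1+r)^{2d}\cN$. The factor $r^k$ cancels the factor $\ell^k$, and the sum over the modes converges because $\xi$ is smooth.
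\end{proof}

\subsection{The Duhamel scalar product and the force}

In the classical case we set $(A,B)=T^{-1}\langle\overline AB\rangle$. In the quantum case, let $E_n$ be the eigenvalues of $H$ and $\lambda_n$ their weights in the state. We identify observables with their matrices in an eigenbasis and set
$$(A,B)=\sum_{m,n}\kappa_{mn}\overline{A_{mn}}B_{mn},\qquad\kappa_{mn}=\frac{\lambda_n-\lambda_m}{E_m-E_n}\geq0,$$
with $\kappa_{mn}=\lambda_n/T$ when $E_m=E_n$. For $T=0$ we take the limit of these weights. They are then infinite between two ground states, and we agree that $\ii\cdot0=0$. In both cases we write $\|A\|^2=(A,A)$.

The number $\|Q(f)\|^2$ is the static susceptibility in the direction $f$. A perfect conductor responds to the potential $-f$ with the charge $W^{-1}f$, so that its susceptibility is $\|f\|_*^2$. We therefore introduce the \emph{screening defect}
\begin{equation}
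\Xi_b(f)=\|Q(f)\|^2-\|f\|_*^2\in(-\ii,+\ii].
\label{eq:def_Xi}
\end{equation}

Next we define the force $Y(\xi)$ conjugate to a deformation. In the classical case,
$$Y(\xi)=(N\ell^\alpha)^{-1/2}\Big(\cD_\xi U_b-T\sum_j(\dv\xi)(x_j/\ell)\Big).$$
In the quantum case we use the skew-adjoint operator $\cA_\xi=\cD_\xi+\frac12\sum_j(\dv\xi)(x_j/\ell)$ and set
$$Y(\xi)_{mn}=(N\ell^\alpha)^{-1/2}(E_n-E_m)(\cA_\xi)_{mn}.$$
This makes sense since the eigenfunctions are in $H^1$. In both cases we have
\begin{equation}
(Y(\xi),B)=(N\ell^\alpha)^{-1/2}\av{\cD_\xi B}
\label{eq:IBP}
\end{equation}
for every smooth symmetric function $B$ of the positions. In the classical case this is an integration by parts. Since $e^{-U_b/T}$ vanishes to infinite order at collisions, $B$ and $\nabla B$ may even have power singularities there. In the quantum case, \eqref{eq:IBP} is the identity $\sum_{m,n}(\lambda_n-\lambda_m)(\cA_\xi)_{nm}B_{mn}=\av{[\cA_\xi,B]}$, where the sum converges absolutely because $\av K<\ii$.

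\begin{lemma}[The force is almost linear]\label{lem:force}
For every smooth function $u$ we have
\begin{equation}
|\av{\nu[u]}|\leq CN\ell^{-\alpha}.
\label{eq:mean}
\end{equation}
For every vector field $\xi$ and every test function $f$ we have
\begin{equation}
\|Y(\xi)-Q(f)\|^2\leq\|g_\xi-f\|_*^2+\Xi_b(f)+C\ell^{-\alpha}.
\label{eq:key}
\end{equation}
\end{lemma}

\begin{proof}
We first show that
\begin{equation}
|\av{\cD_\xi U_b}|\leq CN,\qquad N\ell^\alpha\|Y(\xi)\|^2\leq\av{\cD_\xi^2U_b}+CN.
\label{eq:Ward}
\end{equation}
In the classical case it suffices to take $B=1$ and $B=Y(\xi)$ in~\eqref{eq:IBP}.

In the quantum case, let $E(\tau)$ be the energy of the state after conjugation by the unitary $V=e^{-\tau\cA_\xi}$, which moves all the particles by $\Phi_\tau$. After a change of variables, the kinetic energy of $V\Psi$ takes the form
$$\hbar^2\sum_j\int\big|R_\tau(x_j/\ell)\nabla_{x_j}\Psi+\ell^{-1}r_\tau(x_j/\ell)\Psi\big|^2,$$
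with a smooth matrix $R_\tau$ and a smooth vector $r_\tau$ depending only on $\xi$. By Lemma~\ref{lem:energy} and dominated convergence, $E$ is of class $C^2$, with
$$E'(0)=\av{\cD_\xi U_b}+O(N),\qquad E''(0)=\av{\cD^2_\xi U_b}+O(N).$$
Conjugation does not change the entropy, so $E$ is minimal at $0$ and $E'(0)=0$. In addition,
$$E(\tau)+E(-\tau)-2E(0)=\sum_{m,n}(\lambda_n-\lambda_m)(E_m-E_n)|V_{mn}|^2,$$
and all the terms are non-negative. We divide by $\tau^2$ and use Fatou's lemma. This gives $E''(0)\geq N\ell^\alpha\|Y(\xi)\|^2$ and proves~\eqref{eq:Ward}.

The first bound in~\eqref{eq:Ward} and~\eqref{eq:D1} give~\eqref{eq:mean} for $u=g_\xi$. By~\eqref{eq:xif} and $\nu[1]=0$, this covers all smooth $u$. We then insert~\eqref{eq:D2} in the second bound and apply~\eqref{eq:mean} to $\tilde g_\xi$. We find
$$\|Y(\xi)\|^2\leq\|g_\xi\|_*^2+C\ell^{-\alpha}.$$
Finally, by~\eqref{eq:IBP}, \eqref{eq:gxi} and~\eqref{eq:mean},
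\begin{equation}
(Y(\xi),Q(f))=\frac1N\Big\langle\sum_j(\xi\cdot\nabla f)(x_j/\ell)\Big\rangle=(g_\xi,f)_*+O(\ell^{-\alpha}).
\label{eq:cross}
\end{equation}
Expanding the square on the left of~\eqref{eq:key} concludes the proof.
\end{proof}

\section{Perfect screening}\label{sec:screening}

The left side of~\eqref{eq:key} is non-negative, and this gives the screening defect a sign. We now show that the defect is small for most backgrounds.

\begin{theorem}[Perfect screening]\label{thm:screening}
Consider the classical or the quantum gas. For every profile $b$ and every test function $f$ we have
\begin{equation}
\Xi_b(f)\geq-C\ell^{-\alpha}.
\label{eq:lower}
\end{equation}
Let $b_t=b+tW^{-1}f$, and let $0<\eps\leq1$ satisfy $\eps\|W^{-1}f\|_{L^\ii}\leq\frac12\min b$. Then
\begin{equation}
\boxed{\frac1{2\eps}\int_{-\eps}^\eps|\Xi_{b_t}(f)|\,dt\leq\frac C{\eps\,\ell^\alpha}.}
\label{eq:screening}
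\end{equation}
\end{theorem}

\begin{proof}
The bound~\eqref{eq:lower} is~\eqref{eq:key} for the vector field~\eqref{eq:xif}. Next, let $F=\sum_jf(x_j/\ell)$. Up to a constant, $U_{b_t}=U_b-t\ell^\alpha F$. Let $h(t)$ be the expectation of $F/N$ for the profile $b_t$. For $T>0$, Duhamel's formula gives
$$h'(t)=\frac{\ell^\alpha}N\|F-\av F\|^2=\Xi_{b_t}(f)+\|f\|_*^2.$$
On the other hand, \eqref{eq:mean} says that
$$h(t)=\int_\bT fb+t\|f\|_*^2+O(\ell^{-\alpha}),$$
uniformly for $|t|\leq\eps$. Therefore
\begin{equation}
\int_{-\eps}^\eps\Xi_{b_t}(f)\,dt\leq h(\eps)-h(-\eps)-2\eps\|f\|_*^2\leq C\ell^{-\alpha}.
\label{eq:integral}
\end{equation}
For the quantum gas at $T=0$, the first inequality in~\eqref{eq:integral} follows from Fatou's lemma by letting $T\to0$ at fixed $N$ and $\ell$. The second is again~\eqref{eq:mean}. Since $|\Xi_{b_t}(f)|\leq\Xi_{b_t}(f)+2C\ell^{-\alpha}$ by~\eqref{eq:lower}, we obtain~\eqref{eq:screening}.
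\end{proof}

In order to treat all directions at once we use a random profile. Let $e_1,e_2,\dots$ be an enumeration of the functions $\cos(2\pi n\cdot y)$ and $\sin(2\pi n\cdot y)$, with one $n$ from each pair $\pm n\neq0$, and let $\cP\subset\cH$ be their linear span. Fix any profile $b^{(0)}$. Choose numbers $a_j>0$ with $\sum_ja_j\leq\frac14\min b^{(0)}$ and $\sum_ja_j\|e_j\|_{C^k}<\ii$ for all $k$. For $0\leq\eps\leq1$ we set
\begin{equation}
b^{(\eps)}=b^{(0)}+\eps\sum_{j\geq1}a_jX_je_j,
\label{eq:random}
\end{equation}
where the $X_j$ are independent and uniform in $[-1,1]$.

We say that a sequence of systems $(N_i,\ell_i,b_i)$ is \emph{perfectly screening} if $\ell_i\to\ii$, if $b_i$ converges in $C^\ii(\bT)$ to a profile, and if $\Xi_{b_i}(f)\to0$ for all $f\in\cP$.

\begin{corollary}[Almost every background screens perfectly]\label{cor:ae}
Let $\eps_i\in(0,1]$ be a convergent sequence and let $b_i=b^{(\eps_i)}$.
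\begin{enumerate}
\item If $\sum_i\eps_i^{-1}\ell_i^{-\alpha}<\ii$, then $(N_i,\ell_i,b_i)$ is almost surely perfectly screening.
\item If $\eps_i\ell_i^\alpha\to\ii$, then every limit which is valid for perfectly screening sequences holds in probability.
\item Let $\eps>0$ be fixed and $\ell=N^{1/d}$. Almost surely, there is a set of integers $N$ of density one along which $(N,\ell,b^{(\eps)})$ is perfectly screening.
\end{enumerate}
\end{corollary}

In the physical case, (1) applies to a fixed $\eps$ and $\ell_i=i$, whatever the volumes are.

\begin{proof}
The function $We_j$ is a multiple of $e_j$. We condition on all the variables except $X_j$ and apply~\eqref{eq:screening}, which gives $\bE|\Xi_{b^{(\eps)}}(e_j)|\leq C_j\eps^{-1}\ell^{-\alpha}$. By~\eqref{eq:lower}, the quadratic form $\Xi_b+C\ell^{-\alpha}\|\cdot\|_*^2$ is non-negative on the span of $e_1,\dots,e_J$, for some $C$ depending on $J$. It is thus controlled by its diagonal entries, and it is enough to show that
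$$D:=\sum_{j\geq1}2^{-j}C_j^{-1}|\Xi_{b^{(\eps)}}(e_j)|$$
tends to zero. We have $\bE D\leq\eps^{-1}\ell^{-\alpha}$, and (1) follows. In case (2), every subsequence has a further subsequence to which (1) applies. In case (3) we have $\sum_ND_N/N<\ii$ almost surely. By Kronecker's lemma the Ces\`aro means of $D_N$ tend to zero, hence $D_N\to0$ along a set of density one.
\end{proof}

\section{Fluctuations of the classical gas}\label{sec:classical}

For the classical gas we have $\av{Q(f)^2}=T\|f\|_*^2+T\,\Xi_b(f)$, so that Theorem~\ref{thm:screening} is already the Stillinger--Lovett sum rule. We now show that this rule forces the whole law to be Gaussian. We denote by $\Delta_b(f)$ the total variation distance between the law of $Q(f)$ and the centered normal law of variance $T\|f\|_*^2$. In this section the constants also depend on a lower bound for $\|f\|_*$.

\begin{theorem}[Gaussian fluctuations]\label{thm:CLT}
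Let $T>0$, let $f\neq0$ be a test function and $\sigma^2=T\|f\|_*^2$. For every profile $b$ we have
\begin{equation}
\Delta_b(f)^2\leq C\big(|\Xi_b(f)|+\ell^{-\alpha}\big).
\label{eq:TV}
\end{equation}
In particular, with $b_t$ and $\eps$ as in Theorem~\ref{thm:screening},
\begin{equation}
\boxed{\frac1{2\eps}\int_{-\eps}^\eps\Delta_{b_t}(f)^2\,dt\leq\frac C{\eps\,\ell^\alpha}.}
\label{eq:CLT}
\end{equation}
Moreover, for every profile $b$ we can write $Q(f)=Y+Z$, where $\av{Z^2}\leq T\,\Xi_b(f)+C\ell^{-\alpha}$ and, for all $u,v\in\R$,
\begin{equation}
\left|\av{e^{iuY+ivZ}}-e^{-\sigma^2u^2/2}\av{e^{ivZ}}\right|\leq C|u|(|u|+|v|)\,\ell^{-\alpha/2}.
\label{eq:indep}
\end{equation}
\end{theorem}

Since $Q$ is linear, the variables $Q(f)$ with $f\in\cP$ converge jointly along any perfectly screening sequence. For $\alpha=2$ their covariance $(T/c_0)\int\nabla f\cdot\nabla g$ says that the electric potential converges to a Gaussian free field.

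\begin{proof}
Let $\xi$ be given by~\eqref{eq:xif}, $Y=Y(\xi)$, $Q=Q(f)$ and $Z=Q-Y$. The bound on $\av{Z^2}$ is~\eqref{eq:key}. With the notation $\partial=T(N\ell^\alpha)^{-1/2}\cD_\xi$, the identity~\eqref{eq:IBP} reads $\av{YB}=\av{\partial B}$. We have $\partial Q=\sigma^2+TN^{-1}\nu[\xi\cdot\nabla f]$ and, by~\eqref{eq:D2},
$$\big|\partial Y-\sigma^2-TN^{-1}\nu[\tilde g_\xi]\big|\leq\frac{C\cS}{N\ell^\alpha}.$$
Lemma~\ref{lem:energy} therefore gives
\begin{equation}
\av{|\partial Q-\sigma^2|}+\av{|\partial Y-\sigma^2|}+\av{|\partial Z|}\leq C\ell^{-\alpha/2}.
\label{eq:partial}
\end{equation}

By Stein's lemma~\cite[Lemma~2.4]{CGS}, $\Delta_b(f)$ is bounded by a constant times the supremum of $|\av{\sigma^2h'(Q)-Qh(Q)}|$ over all $h\in C^1(\R)$ with $|h|,|h'|\leq1$. Since
$$\av{Qh(Q)}=\av{h'(Q)\,\partial Q}+\av{Zh(Q)},$$
we obtain~\eqref{eq:TV}. Then~\eqref{eq:CLT} follows from Theorem~\ref{thm:screening}.

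Finally, let $\psi(u)=\av{e^{iuY+ivZ}}$. By~\eqref{eq:partial},
$$\psi'(u)=-\av{(u\,\partial Y+v\,\partial Z)e^{iuY+ivZ}}=-\sigma^2u\,\psi(u)+O\big((|u|+|v|)\ell^{-\alpha/2}\big).$$
Integrating this differential equation gives~\eqref{eq:indep}.
\end{proof}

\begin{remark}[Exceptional backgrounds]
By the proof of Lemma~\ref{lem:deform}, $Z$ is the fluctuation of a stress, weighted by $\nabla\xi$. One can imagine that it is large for a special background, in which two macroscopic arrangements of phases have the same probability. We do not know whether this happens. Excluding it for one given background seems to require information on the phases, which our proof never uses.
\end{remark}

\begin{remark}[All Riesz potentials]
For $\ell=L$, Theorem~\ref{thm:CLT} holds in the whole range $0<s<d$ considered in~\cite{LLS18}. Indeed, we used $\alpha\leq2$ only in the case $|p|<2r$ of~\eqref{eq:symbol}. If $\alpha>2$ and $\ell=L$, then $|M_k|\leq C\ell^{\alpha-k}$ on the dual lattice. Thus~\eqref{eq:symbol} holds with the additional factor $(\ell r)^{\alpha-k}$, which is absorbed by the decay of $\widehat\xi_n$.
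\end{remark}

We now turn to the confined Coulomb gas studied in~\cite{Serfaty}. Let $d\geq3$ and $s=d-2$. Let $V$ be a continuous potential on $\R^d$ whose equilibrium measure is a bounded probability density $b$ of compact support. This means that, for a suitable constant $c_V$, the function
$$\zeta=V+b*|x|^{2-d}-c_V$$
is non-negative and vanishes on the support of $b$. We assume that $\int_{\R^d}e^{-\zeta/T}<\ii$ and that $b$ is smooth and positive in an open set $O$. We take $\ell=N^{1/d}$ and consider the Gibbs measure at temperature $T$ of
\begin{equation}
\sum_{j<k}\frac1{|x_j-x_k|^{d-2}}+\ell^2\sum_{j=1}^N(V+tf)(x_j/\ell).
\label{eq:confined}
\end{equation}

\begin{theorem}[Confined Coulomb gas]\label{thm:confined}
Let $T>0$ and $0\neq f\in C^\ii_c(O)$. Let $\Delta(t)$ be the total variation distance between the law of the centered variable $N^{\frac1d-\frac12}\big(\sum_jf(x_j/\ell)-\langle\sum_jf(x_j/\ell)\rangle\big)$ and the centered normal law of variance $(T/c_0)\int|\nabla f|^2$. There are constants $\eps_0,C>0$ such that, for all $N$ and all $0<\eps\leq\eps_0$,
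$$\frac1{2\eps}\int_{-\eps}^\eps\Delta(t)^2\,dt\leq\frac C{\eps N^{2/d}}.$$
\end{theorem}

\begin{proof}
We replace $\Lambda$ and $\bT$ by $\R^d$, and $G$ by $|x|^{2-d}$. For small $t$, the function $b_t=b+t\Delta f/c_0$ is a probability density, positive in $O$. Up to a constant, \eqref{eq:confined} equals $U_{b_t}+\ell^2\sum_j\zeta(x_j/\ell)$.

Step 1 of the proof of Lemma~\ref{lem:energy} is unchanged, with $(2\pi)^{-d}\int dp$ in place of $N^{-1}\sum_p$. In Step 2 we use the reference probability proportional to $e^{-\ell^2\zeta(x/\ell)/T}$, whose normalization is at most $CN$. This gives $\av\cS\leq CN$, hence~\eqref{eq:LLN} for $u\in C_c^\ii$. Lemma~\ref{lem:deform} holds for $\xi\in C_c^\ii(O,\R^d)$, with Fourier integrals in place of series. Since $\zeta=0$ in $O$, \eqref{eq:IBP} and~\eqref{eq:Ward} also hold for these fields.

We deduce~\eqref{eq:mean} for all $u=g_\xi$ with $\xi\in C^\ii_c(O,\R^d)$. This class contains every $u\in C_c^\ii(O)$, by the choice $\xi=\nabla u/(c_0b_t)$. For $\xi=\nabla f/(c_0b_t)$ it also contains $\tilde g_\xi$, because the first term of $\tilde g_\xi$ is $g_{\xi'}$ with $\xi'=-\xi\dv(b_t\xi)/b_t$ and the second is $2\xi\cdot\nabla f$. Thus~\eqref{eq:key} holds for this $\xi$. The proofs of~\eqref{eq:screening} and~\eqref{eq:TV} use nothing else, and they apply with $t$ replaced by $-t$.
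\end{proof}

\section{Extension to the quantum case}\label{sec:quantum}

In the quantum gas the variance is not proportional to the susceptibility, and we need to know at which frequencies the charge oscillates. These are given by the operator
\begin{equation}
\Omega_b^2f=-2W\dv(b\nabla f)=g_{2\nabla f},\qquad(f,\Omega_b^2g)_*=2\int_\bT b\,\nabla f\cdot\nabla g.
\label{eq:Omega}
\end{equation}
For $z\geq0$ and a test function $v$, the equation $(\Omega_b^2+z)u=v$ reads $-2\dv(b\nabla u)+zW^{-1}u=W^{-1}v$. It has a smooth solution, by the Lax--Milgram theorem and elliptic regularity. Hence $(\Omega_b^2+z)\cP$ is dense in $\cH$, and $\Omega_b^2$ is essentially self-adjoint on $\cP$. Since $\alpha\leq2$, its square root $\Omega_b$ is bounded below by a positive constant.

The unit of energy of the oscillations is $\eta=\hbar\,\ell^{\alpha/2-1}$, which is just $\hbar$ in the Coulomb case. We set $Q(f;t)=e^{itH/\eta}Q(f)e^{-itH/\eta}$ and
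$$\Theta(\omega)=\frac{\eta\omega}2\coth\left(\frac{\eta\omega}{2T}\right),$$
with $\Theta(\omega)=\eta|\omega|/2$ for $T=0$.

\begin{theorem}[Plasma oscillations]\label{thm:quantum}
Let $\hbar>0$ and $T\geq0$. Consider a perfectly screening sequence with limiting profile $b$, for instance one of those provided by Corollary~\ref{cor:ae}. Let $\Omega=\Omega_b$, $0\neq f\in\cP$ and $\sigma^2=(f,\Theta(\Omega)f)_*$. Then, for every $t\in\R$,
\begin{equation}
\boxed{\av{Q(f;t)Q(f)}=\big(f,\Theta(\Omega)\cos(t\Omega)f\big)_*-\frac{i\eta}2\big(f,\Omega\sin(t\Omega)f\big)_*+o(\sigma^2).}
\label{eq:quantum}
\end{equation}
Moreover, the law of $Q(f)/\sigma$ converges to the standard normal law.
\end{theorem}

For $d=3$ and $s=1$, the variance $\sigma^2$ is~\eqref{eq:intro_variance}, and $\Omega=\omega_p$ if $b=1$. For $d=2$, $s=1$ and $b=1$ we obtain the plasmon energy $\hbar\sqrt{4\pi|k|}$ at wave vector $k$, and a ground state structure factor proportional to $|k|^{3/2}$.

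\begin{proof}
We omit the index of the sequence, and all limits are taken along it. For each $f\in\cP$, the norm $\|Q(f)\|$ is eventually finite.

\medskip
\noindent\textbf{Step 1. Two exact identities.} Let $\cL$ be the multiplication of matrices by $\omega_{mn}=(E_m-E_n)/\eta$. It is self-adjoint for the Duhamel product. A direct computation gives $[H,Q(f)]=-\eta^2(N\ell^\alpha)^{-1/2}\cA_{2\nabla f}$ in the sense of forms. Hence
\begin{equation}
\cL^2Q(f)=Y(2\nabla f).
\label{eq:Newton}
\end{equation}
The second identity is the fluctuation--dissipation relation
\begin{equation}
\frac{\lambda_m+\lambda_n}2=\kappa_{mn}\Theta(\omega_{mn}),\qquad\frac{\lambda_n-\lambda_m}2=\kappa_{mn}\frac{\eta\,\omega_{mn}}2.
\label{eq:FDT}
\end{equation}
For $T=0$ we must exclude the pairs of ground states, but a matrix of finite norm vanishes on these pairs.

\medskip
\noindent\textbf{Step 2. Functions of $\cL^2$ become functions of $\Omega^2$.} For a sequence of matrices $A$ and a vector $u\in\cH$, we write $A\rep u$ if for every $\delta>0$ there is a $g\in\cP$ such that
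$$\|u-g\|_*<\delta\qquad\text{and}\qquad\limsup\|A-Q(g)\|<\delta.$$
Perfect screening and polarization give $(Q(f),Q(g))\to(f,g)_*$ on $\cP$. It follows that the relation $\rep$ is real linear, and that $(A,B)\to(u,v)_*$ whenever $A\rep u$ and $B\rep v$. Clearly $Q(f)\rep f$ for $f\in\cP$. By~\eqref{eq:Newton} and~\eqref{eq:key}, we have $\limsup\|\cL^2Q(f)-Q(g)\|\leq\|\Omega^2f-g\|_*$ for all $f,g\in\cP$. Therefore
\begin{equation}
\cL^2Q(f)\rep\Omega^2f.
\label{eq:oscillator}
\end{equation}

Suppose that $A\rep u$. Choose $g\in\cP$ with $\|u-(\Omega^2+1)g\|_*<\delta$. By~\eqref{eq:oscillator} we have $\limsup\|A-(\cL^2+1)Q(g)\|<\delta$. Since both resolvents are contractions, this shows that
$$(\cL^2+1)^{-1}A\rep(\Omega^2+1)^{-1}u.$$
By iteration and the Weierstrass theorem, $\phi(\cL)A\rep\phi(\Omega)u$ for every real, even, continuous function $\phi$ which has a limit at infinity. Taking for $\phi$ a cutoff to large frequencies, we see that the spectral measures of $A$ are tight. We may thus replace $\phi$ by a uniformly bounded sequence of functions which converges locally uniformly. We apply this to $A=(1+\cL^2)Q(f)$ and obtain
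\begin{equation}
\phi(\cL)Q(f)\rep\phi_\ii(\Omega)f\qquad(f\in\cP)
\label{eq:calculus}
\end{equation}
for every sequence of real, even, continuous functions $\phi$ which satisfy $|\phi(\omega)|\leq C(1+\omega^2)$ and converge locally uniformly to $\phi_\ii$.

\medskip
\noindent\textbf{Step 3. Proof of~\eqref{eq:quantum}.} Let $\theta=\Theta/\Theta(1)$. Then
$$\min(1,|\omega|)\leq\theta(\omega)\leq\max(1,|\omega|).$$
If $\alpha=2$ or $T=0$, neither $\theta$ nor $\eta/\Theta(1)$ depends on $\ell$. Otherwise $\theta\to1$ locally uniformly and $\eta/\Theta(1)\to0$. In all cases $\theta$ has a limit $\theta_\ii$, and
\begin{equation}
\frac{\sigma^2}{\Theta(1)}\to(f,\theta_\ii(\Omega)f)_*>0.
\label{eq:sigma}
\end{equation}
Let $Q=Q(f)$. By~\eqref{eq:FDT} and the symmetry of $|Q_{mn}|$,
\begin{align*}
\av{Q(f;t)Q(f)}&=\sum_{m,n}\lambda_ne^{-it\omega_{mn}}|Q_{mn}|^2\\
&=\big(Q,\Theta(\cL)\cos(t\cL)Q\big)-\frac{i\eta}2\big(Q,\cL\sin(t\cL)Q\big).
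\end{align*}
We divide by $\Theta(1)$ and use~\eqref{eq:calculus}. This gives~\eqref{eq:quantum}.

\medskip
\noindent\textbf{Step 4. The law is Gaussian.} Let $B=e^{iuQ/\sigma}$ and $\psi(u)=\av B$. At $T=0$ we have no bound on $\|B\|$, so the classical argument has to be modified. Given $\delta>0$, choose $g\in\cP$ such that $\|\Omega^2g-\theta_\ii(\Omega)f\|_*\leq\delta$, and write
$$Q=\frac{\cL^2}{\theta(\cL)}Q(g)+R.$$
The function $\omega^2/\theta(\omega)$ is extended by continuity at $0$. By~\eqref{eq:calculus},
$$\|\theta(\cL)^{1/2}R\|\to\big\|\theta_\ii(\Omega)^{-1/2}\big(\theta_\ii(\Omega)f-\Omega^2g\big)\big\|_*\leq C\delta.$$
Since $Q$ and $B$ commute, we have
$$\av{QB}=\sum_{m,n}\frac{\lambda_m+\lambda_n}2\,\overline{Q_{mn}}B_{mn}.$$
Because $B$ is unitary, $\sum_{m,n}\frac12(\lambda_m+\lambda_n)|B_{mn}|^2=1$. By the Cauchy--Schwarz inequality and~\eqref{eq:FDT}, the contribution of $R$ to $\av{QB}$ is thus at most $\Theta(1)^{1/2}(C\delta+o(1))$ in modulus. By~\eqref{eq:FDT}, \eqref{eq:Newton} and~\eqref{eq:IBP}, the other contribution is
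\begin{align*}
\Theta(1)\big(Y(2\nabla g),B\big)&=\frac{iu\,\Theta(1)}\sigma\Big\langle\frac2N\sum_j(\nabla g\cdot\nabla f)(x_j/\ell)\,B\Big\rangle\\
&=\frac{iu\,\Theta(1)}\sigma\Big((\Omega^2g,f)_*\,\psi(u)+o(1)\Big),
\end{align*}
where we used~\eqref{eq:LLN} in the last line. Now $\psi'(u)=i\av{QB}/\sigma$. In view of~\eqref{eq:sigma}, we have shown that
$$|\psi'(u)+u\psi(u)|\leq(1+|u|)\big(C\delta+o(1)\big),$$
uniformly in $u$, where $C$ does not depend on $g$. Since $\delta$ is arbitrary and $\psi(0)=1$, we conclude that $\psi(u)\to e^{-u^2/2}$.
\end{proof}

We close with a quantitative statement for the uniform gas in the physical case. Let $k=(2\pi/\ell,0,0)$. In the background $1+t\cos(k\cdot x)$, we define the structure factor $S_t(k)$ as the variance of $\sqrt{2/N}\sum_j\cos(k\cdot x_j)$. For $t=0$ the state is translation-invariant, and this is the usual quantity $N^{-1}\langle|\sum_je^{ik\cdot x_j}|^2\rangle$. Let $f(y)=\cos(2\pi y_1)$ and let $\mu_t$ be the spectral measure of $Q(f)$ for $|\cL|$. This measure describes the absorption spectrum of the gas at wave vector $k$.

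\begin{theorem}[Uniform electron gas]\label{thm:uniform}
Let $d=3$, $s=1$, $\hbar>0$ and $T\geq0$. There is a constant $C$, independent of $N$ and $k$, such that for $|k|^2\leq\eps\leq1/2$
\begin{align}
\frac1{2\eps}\int_{-\eps}^\eps\int_0^\ii(\omega^2-\omega_p^2)^2\,d\mu_t(\omega)\,dt&\leq C\left(\eps^2+\frac{|k|^2}\eps\right),\label{eq:width}\\
\frac1{2\eps}\int_{-\eps}^\eps\left|\frac{S_t(k)}{S_{\rm RPA}(k)}-1\right|dt&\leq C\left(\eps+\frac{|k|}{\sqrt\eps}\right).\label{eq:S}
\end{align}
Without any averaging, we have $S_0(k)\geq(1-C|k|^2)S_{\rm RPA}(k)$.
\end{theorem}

The choice $\eps=|k|^{2/3}$ gives~\eqref{eq:intro_uniform}, and a plasmon line of width at most $C|k|^{2/3}$ on average.

\begin{proof}
Here $W^{-1}f=\pi f$ and $\|f\|_*^2=\pi/2$. By~\eqref{eq:FDT} and~\eqref{eq:SRPA},
\begin{equation}
\frac{S_t(k)}{S_{\rm RPA}(k)}=\frac{\av{Q(f)^2}}{\Theta(\omega_p)\|f\|_*^2},\qquad\av{Q(f)^2}=\int\Theta\,d\mu_t,
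\label{eq:ratio}
\end{equation}
where the second identity holds whenever $\Xi(t):=\Xi_{1+tf}(f)$ is finite. We have $\|\Omega_{1+tf}^2f-\omega_p^2f\|_*\leq C|t|$. Hence~\eqref{eq:Newton} and~\eqref{eq:key} give
$$\int(\omega^2-\omega_p^2)^2d\mu_t=\|Y(2\nabla f)-Q(\omega_p^2f)\|^2\leq C\big(t^2+|\Xi(t)|+|k|^2\big),$$
and~\eqref{eq:width} follows from Theorem~\ref{thm:screening}. The total mass of $\mu_t$ is $\|f\|_*^2+\Xi(t)$, and $|\Theta(\omega)-\Theta(\omega_p)|\leq C|\omega^2-\omega_p^2|$. We therefore obtain~\eqref{eq:S} from~\eqref{eq:ratio}, \eqref{eq:width}, \eqref{eq:screening} and the Cauchy--Schwarz inequality.

For $t=0$ we only use the restriction of $\mu_0$ to $\omega>0$. The density is constant, so that there is no error term in~\eqref{eq:cross} and $\int\omega^2d\mu_0=\omega_p^2\|f\|_*^2$. Applying~\eqref{eq:key} with the test function $0$ gives $\int\omega^4d\mu_0\leq\omega_p^4\|f\|_*^2+C|k|^2$. The function
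$$\frac{\Theta(\omega)}{\omega^2}=T\sum_{n\in\Z}\frac1{\omega^2+(2\pi nT/\hbar)^2}$$
is convex and decreasing in $\omega^2$, and so is its limit at $T=0$. Jensen's inequality for the measure $\omega^2d\mu_0$ yields
$$\av{Q(f)^2}\geq\int_{\omega>0}\Theta\,d\mu_0\geq(1-C|k|^2)\,\Theta(\omega_p)\|f\|_*^2,$$
which is the last claim.
\end{proof}

\end{document}
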